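\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\zz}{\mathsf z}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Lie}{\mathcal L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Einstein equations and two events]{Inverse problems for Einstein equations: sources near one event and a single reading at another}
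\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We study the Einstein--scalar field equations on a 4-dimensional globally hyperbolic spacetime. A freely falling observer operates small sources in an arbitrarily small neighborhood of an event $p^-$. After a fixed proper time, at an event $p^+$, the observer records one component of the curvature tensor. We prove that this one number, as a function of the source, determines the metric and the scalar fields up to isometry in the whole diamond $I^+(p^-)\cap I^-(p^+)$. No assumption is made on conjugate points or on the topology. We require only that there is no causal symmetry near $p^-$, or that microlocal linearization stability holds there. An example shows that some such hypothesis is needed.}

\tableofcontents

\section{Introduction and main results}

We consider an inverse problem with active measurements for the Einstein equations coupled with scalar fields. Kurylev, Lassas and Uhlmann \cite{KLU} showed that an observer who controls sources and records all fields in a tube around a world line from $p^-$ to $p^+$ can find the conformal class of the metric in the diamond between these events. We ask how much of this experiment is needed. The answer is that the sources may be confined to a neighborhood of $p^-$, and the record may be reduced to one real number at $p^+$. These data determine the metric itself and the scalar fields.

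\subsection{Notations}
Spacetimes are smooth, connected, time-oriented and of signature $(-,+,+,+)$. We write $I^\pm$ and $J^\pm$ for the chronological and causal future and past, and $I(p,q)=I^+(p)\cap I^-(q)$. In a globally hyperbolic spacetime the causal relation is closed, causally related points are joined by a causal geodesic, and $\p I^-(y)=J^-(y)\setminus I^-(y)$, see \cite{ON}.

The bilinear pairing of tensors given by the metric is $\langle\cdot,\cdot\rangle$, and $\odot$ is the symmetrized product. A symmetric 2-tensor $A$ is \emph{TT} for a covector $\xi$ if $A(\xi^\sharp,\cdot)=0$ and $\tr A=0$.

\subsection{Formulation of the inverse problem}

\subsubsection{Earlier results}
The result of \cite{KLU} assumes microlocal linearization stability, which we recall below. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} proved it when four of the scalar fields have independent differentials, and recovered also the conformal factor in vacuum regions. Uhlmann and Wang \cite{UW} recovered the metric up to isometry. They assume microlocal linearization stability and the absence of conjugate points, and indicate that the latter assumption can be removed. In these works both the sources and the observations fill a tube around the whole world line.

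Smaller data sets have been studied for scalar non-linear wave equations. Feizmohammadi, Lassas and Oksanen \cite{FLO} place the sources and the receivers along two disjoint world lines. These are so long that every point of the diamond lies on a light ray from the sources and on a light ray to the receivers. Nursultanov, Oksanen and Tzou \cite{NOT} observe along one world line and use sources in a tube around it. In our setting, already in Minkowski geometry, most points of the diamond lie on no light ray from the sources and on no light ray to the receiver.

\subsubsection{Einstein equations}
Fix $L\geq0$ and $V\in C^\infty(\R^L)$. For $u=(g,\phi)$, where $g$ is a Lorentzian metric and $\phi$ is $\R^L$-valued, consider
\begin{equation}\label{E}
\Ein(g)=\mathbf T(g,\phi)+\F^1,\qquad \square_g\phi-V'(\phi)=\F^2.
\end{equation}
Here $\mathbf T=d\phi\cdot d\phi-(\frac12\tr(d\phi\cdot d\phi)+V(\phi))g$ and $d\phi\cdot d\phi=\sum_l d\phi_l\otimes d\phi_l$. Where the source $\F=(\F^1,\F^2)$ vanishes, the first equation reads
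\begin{equation}\label{Ric}
\Ric(g)=d\phi\cdot d\phi+V(\phi)g.
\end{equation}
The case $L=0$ is the vacuum with a cosmological constant.

A \emph{background} is a smooth solution $\hat u=(\hat g,\hat\phi)$ with $\F=0$ such that $(M,\hat g)$ is globally hyperbolic. Let $\hat\mu$ be a future-directed time-like geodesic of unit speed, and let $\hat e$ be a parallel unit normal field along it. Put $p^-=\hat\mu(0)$ and $p^+=\hat\mu(\ell)$, where $\ell>0$. Let $\bt$ be a Cauchy temporal function with $p^-\in\Sigma=\{\bt=0\}$, and fix $t_0>\bt(p^+)$.

\subsubsection{Definition of the measurement}
Let $W$ be a small neighborhood of $p^-$ and $W^-=W\cap\{\bt\leq0\}$. An \emph{experiment} is a smooth solution $(u,\F)$ of \eqref{E} in $\{\bt<t_0\}$ such that
\begin{itemize}
\item[(a)] in $\{\bt\leq0\}$ we have $u=\hat u$ outside a compact subset of $W$;
\item[(b)] $\F=0$ in $\{\bt\geq0\}$;
\item[(c)] $\Sigma$ is a space-like Cauchy surface for $g$.
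\end{itemize}
Thus $\F$ is supported in $W^-$ and is determined by $u|_{W^-}$. The conservation law for the source follows from \eqref{E}.

Let $\mu$ be the $g$-geodesic, and $e$ the parallel field along it, that agree with $\hat\mu$ and $\hat e$ before they enter $W$. The \emph{reading} of the experiment is the tidal acceleration
\[
m(u)=R_g(e,\dot\mu,\dot\mu,e)\big|_{\mu(\ell)}\in\R,
\]
where $R_g$ is the curvature tensor. By uniqueness for the Cauchy problem, $m(u)$ depends only on $u|_{W^-}$ whenever it is defined.

\subsubsection{Conditions at the initial event}
We use either one of two local conditions.
\medskip

\noindent{\bf Assumption K (no causal symmetry).} {\it No connected neighborhood of $p^-$ carries a non-zero Killing field $X$ with $X\hat\phi=0$ and $\hat g(X,X)\leq0$.}
\medskip

\noindent{\bf Assumption $\mu$-LS (microlocal linearization stability, \cite{KLU}).} {\it We have $L\geq1$, and the following holds near $p^-$. Let $Y$ be a space-like 2-surface, $(y,\eta)\in N^*Y$ a null covector and $O$ a neighborhood of $y$. Prescribe a principal symbol at $(y,\eta)$ whose tensor part annihilates $\eta^\sharp$. Then there is a smooth one-parameter family of $C^{13}$ solutions of \eqref{E} in wave gauge, starting from $\hat u$ and produced by sources supported in $O$. Its linearized source is a classical conormal distribution on $Y$ with the prescribed symbol, microlocally supported as close to $(y,\pm\eta)$ as desired.}
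\medskip

Condition A of \cite{KLU} and condition (ND) of \cite{KLOU} both imply that the $d\hat\phi_l$ span $T^*_{p^-}M$. Hence they imply Assumption K. Unlike them, Assumption K allows any number of scalar fields, vacuum backgrounds and space-like symmetries.

\subsection{Main results}

\begin{theorem}\label{main}
Let $(M_j,\hat u_j)$, $j=1,2$, be backgrounds with observers $(\hat\mu_j,\hat e_j)$, and with the same $L$, $V$ and $\ell$. Let a neighborhood $W$ of $p^-=p_1^-$ be identified with a neighborhood of $p_2^-$ so that $\hat u_j$, $\hat\mu_j$, $\hat e_j$ and $\Sigma_j$ agree in $W$. Let Assumption K or Assumption $\mu$-LS hold. Suppose that, for some $k$ and $\delta>0$,
\[
m(u_1)=m(u_2)
\]
whenever $u_j$ are experiments on $M_j$ with defined readings that agree in $W^-$ and satisfy $\|u_j-\hat u_j\|_{C^k(W^-)}<\delta$. Then there is a diffeomorphism $\Psi:I(p^-,p_1^+)\to I(p^-,p_2^+)$, equal to the identity near $p^-$, such that
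\[
\Psi^*\hat g_2=\hat g_1,\qquad \hat\phi_2\circ\Psi=\hat\phi_1.
\]
\end{theorem}

By \cite{BS}, the surfaces $\Sigma_j$ can always be chosen to agree once $W$ is made smaller. The data in \cite{KLU,KLOU} list the fields in a whole tube, so they contain the pairs $(u|_{W^-},m(u))$ for any two events on the world line. By finite speed of propagation the diamond is, up to its boundary, the largest region accessible to all arbitrarily small $W$. As in \cite{KLU}, the potential $V$ is regarded as known.

The condition at $p^-$ cannot be omitted.
\medskip

\noindent{\bf Example.} Let $V=0$ and $\hat\phi=0$. Let $M_1$ be Minkowski space and $M_2=\R\times\R^3/\mathbb Z^3$, with observers at rest and $\ell>2$. The Cauchy data of an experiment on $\Sigma$ are trivial outside a small ball, and they satisfy the dominant energy condition. Regarded as data on $\R^3$, they have zero mass. By the rigidity part of the positive mass theorem \cite{SY} they are induced by a hypersurface of Minkowski space. Hence the solution is flat for $\bt\geq0$, and $m\equiv0$ on both manifolds. However, only the first diamond is simply connected. We do not claim that every causal symmetry causes such a failure.
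\medskip

\noindent{\bf The outline of the proof of Theorem \ref{main}.} We follow the higher order linearization method of \cite{KLU}, with interactions of three Gaussian beams as in \cite{FLO}. The new ingredient is that we linearize at every small perturbation of the background. This is used in three ways.

First, a source can deflect the observer. Thus the one reading gives access to all events near $p^+$, and it detects interactions on the past light cones of these events.

Second, suppose that two regions have been matched conformally for \emph{all} small sources. Then they act as a new receiver. This lets us work backwards along every light ray that leaves the source.

Third, the same principle applied inside one manifold shows that an exact refocusing of rays cannot persist under all perturbations. This excludes cancellations between several interaction points. It replaces the use of earliest light observations, which are not available here.

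The geometry is prepared in Sec.\ \ref{S2}. The interaction is computed in Sec.\ \ref{S3} and detected in Sec.\ \ref{S4}. In Sec.\ \ref{S5} we determine the fields along the rays, using wave amplitudes to fix the conformal factor in the spirit of \cite{LUW,UW}, and then fill in the diamond by uniqueness for the Cauchy problem. The sources are constructed in Appendix \ref{App}.

\section{Geometry of the light rays in perturbed spacetimes}\label{S2}

From now on the hypotheses of Theorem \ref{main} are in force. They are symmetric in $M_1$ and $M_2$, so each statement below also holds with the two manifolds interchanged.

\subsection{The family of perturbations}
Choose coordinates $(x^0,x)$ near $p^-$ in which $\Sigma=\{x^0=0\}$ and $x^0$ increases to the future. Let $B\subset\Sigma$ be a small coordinate ball centered at $p^-$.

The \emph{geometric data} $d$ of a solution consist of the induced metric and the second fundamental form of $\Sigma$, and of $\phi$ and its normal derivative. They satisfy the constraint equations $\Phi(d)=0$, see \eqref{Phi}. Let $\X$ and $\Y$ be the spaces of smooth variations of $d$ and of $\Phi$ that are supported in $\overline B$. The condition at $p^-$ is used only in the next result, which is proved in Appendix \ref{App}.

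\begin{proposition}\label{sources}
The set $\{d\in\hat d+\X:\Phi(d)=0\}$ has a relatively open subset $\mathcal R$, whose closure contains $\hat d$, with the following property. For $d\in\mathcal R$ there are a continuous linear map $S:\Y\to\X$ and a smooth map $w$ from a neighborhood of $0$ in $\X$ to $\Y$ such that $D\Phi(d)S$ is an isomorphism of $\Y$, $w(0)=0$, and
\[
\Phi(d+\zz+Sw(\zz))=0.
\]
\end{proposition}

Let $H(g)_a=g_{ab}g^{cd}(\Gamma^b_{cd}-\hat\Gamma^b_{cd})$. The reduced equations are $\mathcal E(u)=0$, where $\mathcal E(u)$ has the components
\begin{equation}\label{red}
\begin{gathered}
-2\big(\Ric(g)-\nabla\odot H(g)-d\phi\cdot d\phi-V(\phi)g\big),\\
g^{ab}\hat\nabla_a\hat\nabla_b\phi-V'(\phi).
\end{gathered}
\end{equation}
We recall the standard theory \cite{CB,Ri}. Let $f$ consist of geometric data $d$ and of a lapse and a shift on $\Sigma$. Then $f$ determines, by a non-linear differential operator, unique Cauchy data for $u$ with $H=0$ on $\Sigma$. If $\Phi(d)=0$, the solution of $\mathcal E(u)=0$ has $H\equiv0$ and solves \eqref{E} with $\F=0$.

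Let $\hat f$ correspond to the background. Let $\C$ be the set of those $f$ in a small open $C^\infty$-neighborhood of $\hat f$ that satisfy the constraints and equal $\hat f$ outside $B$. Let $\C^*\subset\C$ be the subset where $d\in\mathcal R$. It is an open subset of a complete metric space, and its closure contains $\hat f$.

By Cauchy stability, each $f\in\C$ gives solutions $u_j^f=(g_j^f,\phi_j^f)$ in $\{-1<\bt<t_0+1\}\subset M_j$. They depend continuously on $f$ and smoothly on parameters, and the level sets of $\bt$ are space-like Cauchy surfaces for them. Moreover, $u_1^f=u_2^f$ in a fixed neighborhood $W_0\subset W$ of $\overline B$. When $f$ is given, all geometric notions refer to $g_j^f$.

\subsection{Rays and links}
For a \emph{label} $\nu=(x,\zeta)\in B\times\mathbb S^2$, the \emph{ray} $\gamma=\gamma_j^{f,\nu}$ is the future-directed null geodesic with $\gamma(0)=x$ and $\dot\gamma(0)^\flat|_{T\Sigma}=\zeta$. We call $x$ its base point. Rays with different labels are different geodesics. Hence they meet in $\{0\leq\bt\leq t_0\}$ only finitely many times, and with independent velocities. Put
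\[
\Z_j=\{z=(f,\nu,s):\ f\in\C^*,\ 0<\bt(\gamma_j^{f,\nu}(s))<t_0\},
\]
\[
E_j(z)=\gamma_j^{f,\nu}(s),\qquad \eta_j(z)=\dot\gamma_j^{f,\nu}(s)^\flat.
\]
For fixed $f$, the pairs $(\nu,s)$ parametrize an open subset of the bundle of null directions. In particular, $E_j$ is a submersion.

\begin{definition}
Let $a,b\in\{1,2\}$, possibly equal. A \emph{link} is a continuous map
\[
z=(f,\nu,s)\longmapsto z'=(f,\nu,\sigma(z))
\]
from an open subset of $\Z_a$ to $\Z_b$ such that $E_b(z')$ depends only on $f$ and $E_a(z)$. We write $E_b(z')=\Theta^f(E_a(z))$. We write $z\sim z'$ if some link maps $z$ to $z'$.
\end{definition}

Note that a link is defined for an open set of perturbations $f$.

\begin{lemma}\label{link}
(i) The map $\Theta^f$ is a smooth conformal local diffeomorphism, and it carries $\eta_a(z)$ to $\eta_b(z')$.

(ii) If $f$ depends smoothly on parameters, so does $\Theta^f$. Locally, each $C^k$-norm of a parameter derivative of $\Theta^f$ is bounded by a polynomial in finitely many $C^l$-norms of the parameter derivatives of $g_a^f$ and $g_b^f$.

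(iii) Links are local homeomorphisms, and $\sim$ is an equivalence relation.
\end{lemma}

\begin{proof}
Through each point $q$ choose two different rays in the domain of the link, with spatial directions that are constant in a chart. The rays of $M_b$ with the same labels meet at $\Theta^f(q)$, at continuously varying parameters and with independent velocities. Two of the four coordinate equations for this meeting determine the two parameters, by the implicit function theorem. This gives the smoothness and (ii).

In a variation through null geodesics, the product of the velocity and the variation field is constant along each geodesic. Hence for every variation $\delta z$ with $f$ fixed,
\[
\eta_a(z)(dE_a\,\delta z)=\zeta(\delta x)=\eta_b(z')(d\Theta^f\,dE_a\,\delta z).
\]
Thus $(d\Theta^f)^t\eta_b(z')=\eta_a(z)$. At a given point the covectors $\eta_a(z)$ fill an open set of null directions. So $d\Theta^f$ is invertible, and it maps an open part of the null cone into the null cone. It is therefore conformal. This proves (i).

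By (i), a link is the lift of $\Theta^f$ to the bundles of null directions. So its local inverses and its compositions with other links are locally links.
\end{proof}

\subsection{Configurations of three rays}
A \emph{configuration} in $M_a$ consists of three different points $z_i=(f,\nu_i,s_i)\in\Z_a$, with the same $f$ and the same \emph{vertex} $q=E_a(z_i)$, and of three real numbers $\kappa_i\neq0$. We require that
\[
\xi_0=\xi_1+\xi_2+\xi_3,\qquad \xi_i=\kappa_i\eta_a(z_i),
\]
is null. The null geodesic from $q$ to the future that is tangent to $\xi_0^\sharp$ is called \emph{outgoing}.

Three different null directions are linearly independent. The null directions in their span form the circle through them on the celestial sphere. Hence any four different directions on a circle, the first three of which belong to rays, are the incoming and outgoing directions of a configuration.

The equation $\langle\xi_0,\xi_0\rangle=0$ is affine in $\kappa_3$, with non-zero constant term. So $f$, $q$, the three incoming directions $\theta_i$, and $\kappa_1,\kappa_2$ are local coordinates on the space of configurations.

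\begin{lemma}\label{generic}
The configurations with the following two properties are dense. We call them \emph{generic}.

(i) The three base points are different.

(ii) If $b\in\{1,2\}$ and the rays $\gamma_b^{f,\nu_i}$ have a common point $q'$ with $0\leq\bt(q')\leq t_0$, then $q'=E_b(z_i')$ with $z_i\sim z_i'$ for $i=1,2,3$. The three links have the same map $\Theta$.
\end{lemma}

\begin{proof}
Property (i) is open. Suppose that $x_1=x_2$ on an open set. As $x_i$ is a function of $(f,q,\theta_i)$, the common value is locally a function of $(f,q)$. It is constant along an open set of null directions, so it is locally constant in $q$. This is impossible, as $(q,\theta_1)\mapsto x_1$ is a submersion. Hence (i) is also dense.

Fix a configuration $c_0$ satisfying (i), and fix $b$. The first two rays of $c_0$ meet finitely many times in $\{0\leq\bt\leq t_0\}\subset M_b$. At each meeting solve two of the four coordinate equations, as in Lemma \ref{link}. We obtain finitely many continuous functions $y_k(c)$, and by compactness every meeting point for $c$ near $c_0$ is one of them. The set $K_k$ of those $c$ for which $y_k(c)$ lies on all three rays, with $0\leq\bt\leq t_0$, is closed. We remove the nowhere dense boundaries of the sets $K_k$, for both values of $b$.

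Near a remaining configuration, a common point $q'$ continues to a continuous function $y(c)$ that is a common point for every $c$. When $(f,q,\theta_1,\theta_2)$ is fixed, $y(c)$ lies in a finite set. So it is locally independent of $\theta_3$ and of the $\kappa_i$. In the same way it is independent of $\theta_1$ and of $\theta_2$. Thus $y(c)=\Theta^f(q)$. The proof of Lemma \ref{link} shows that $\Theta^f$ is open, so $0<\bt(y(c))<t_0$. The parameter of $\Theta^f(q)$ on the $i$-th ray defines a link near $z_i$.
\end{proof}

\section{Analysis of three waves in the wave gauge}\label{S3}

A family of smooth sections depending on $\la\geq1$ is \emph{tempered} if each local $C^k$-norm is $O(\la^{N_k})$. It is \emph{slow} if $N_k$ can be chosen independent of $k$, and \emph{negligible} if these norms are $O(\la^{-N})$ for all $N$.

\subsection{Gaussian beams for the linearized equations}
Fix $f\in\C^*$ and let $u=(g,\phi)$ be one of the solutions $u_j^f$. By \eqref{red}, the linearization $P=D\mathcal E(u)$ has the form
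\begin{equation}\label{P}
P(h,\psi)=\big(\square_gh+\nabla\odot Z(h,\psi),\ \square_g\psi\big)+\text{terms of order zero},
\end{equation}
where $Z$ is a bundle map with values in 1-forms.

A \emph{phase} along a null geodesic $\gamma$ is a complex function $\varphi$ near $\gamma$ with the following properties. On $\gamma$ we have $\varphi=0$ and $d\varphi=\kappa\dot\gamma^\flat$, where $\kappa\neq0$ is a real constant. The function $\langle d\varphi,d\varphi\rangle$ vanishes to infinite order on $\gamma$. Finally, $\operatorname{Im}\varphi$ is bounded below by a positive multiple of the squared distance to $\gamma$.

Phases exist along any compact segment, also past conjugate points. Given $a_k|_\Sigma$, the transport equations determine the Taylor series along $\gamma$ of amplitudes $a_k$ such that $P$ maps the \emph{beam} $e^{i\la\varphi}\sum_{k\geq0}\la^{-k}a_k$ to a negligible family, see \cite{Ra}. Sums are asymptotic, and amplitudes are cut off to a thin tube around $\gamma$.

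Below, $\e=(\e_1,\e_2,\e_3)$ is a complex parameter. For non-empty $I\subset\{1,2,3\}$ we write $\p_I=\prod_{i\in I}\p/\p\e_i$, evaluated at $\e=0$.

\begin{lemma}\label{beams}
Let $\nu_1,\nu_2,\nu_3$ have different base points, and let $\kappa_i\neq0$ and $\alpha_i\in\R^L$. Let $A_i$ be a complex tensor at the $i$-th base point that is TT for the ray. There is a smooth family $f(\e)\in\C^*$, depending on $\la$, with $f(0)=f$, such that $v_I=\p_Iu_j^{f(\e)}$ has the following properties for $j=1,2$.

(i) Up to a negligible term, $v_i$ is a beam along $\gamma=\gamma_j^{f,\nu_i}$ with $d\varphi_i=\kappa_i\dot\gamma^\flat$. Near $\Sigma$ it does not depend on $j$. Its leading amplitude on $\gamma$ is $(cA_i+\dot\gamma^\flat\odot\beta,\,c\alpha_i)$, where $A_i$ is extended by parallel transport, $\beta$ is some covector field, and
\begin{equation}\label{transport}
2\langle d\varphi_i,dc\rangle+(\square_g\varphi_i)c=0,\qquad c(0)=1.
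\end{equation}

(ii) For $|I|\geq2$ the Cauchy data of $v_I$ are negligible.
\end{lemma}

\begin{proof}
For a beam $v$ write $DH(v)=i\la e^{i\la\varphi}\sum\la^{-k}b_k$. If $a_k'$ is the metric part of $a_k$, then $b_k$ equals $a_k'(d\varphi^\sharp,\cdot)-\frac12(\tr a_k')d\varphi$ plus terms involving $a_{k-1}$. This linear map of $a_k'$ is surjective, and it annihilates $A_i$ at the base point. So we can choose the $a_k|_\Sigma$ successively so that all $b_k|_\Sigma$ vanish and $a_0=(A_i,\alpha_i)$ at the base point.

By the Bianchi identity, $DH(v)$ formally solves a homogeneous wave equation. Its transport equations show that the $b_k$ vanish to infinite order on $\gamma$. Hence $DH(v)$ is negligible, and $v$ solves the linearized Einstein equations up to a negligible term. So the variation $\zz_i\in\X$ of the geometric data induced by $v$ has negligible $D\Phi(d)\zz_i$.

We may assume that the three beams have disjoint supports on $\Sigma$. Apply Proposition \ref{sources} with $\zz=2\operatorname{Re}\sum\e_i\zz_i$, and add to the lapse and the shift the same combination of their variations. This defines $f(\e)$. Differentiate $\Phi(d+\zz+Sw)=0$. Since $\Phi$ is a differential operator and the supports are disjoint, induction on $|I|$ shows that all $\p_Iw$ are negligible. This gives (ii). By the energy estimates, it also shows that $v_i$ differs negligibly from the beam.

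By \eqref{P}, the leading transport equation is $2\nabla_{d\varphi^\sharp}a_0+(\square_g\varphi)a_0=0$ modulo the parallel subbundle of elements $(\dot\gamma^\flat\odot\beta,0)$. This gives the amplitude in (i).
\end{proof}

We test waves against \emph{packets}. A packet of order $m$ along $\gamma$ is a family $T=\la^me^{i\la\varphi}\sum\la^{-k}T_k$, where $\varphi$ is a phase and the $T_k$ are supported in a small neighborhood of a point of $\gamma$.

\begin{lemma}\label{packets}
(i) We have $\|T\|_{L^1}=O(\la^{m-3/2})$. If $T_0=0$ on $\gamma$, then $\|T\|_{H^{-1}}=O(\la^{m-9/4})$. The integral of $T$ against a slow family is negligible.

(ii) A covector-valued packet of order $m+1$ is, up to a negligible term, the divergence of a trace-free symmetric packet of order $m$.

(iii) If $T$ is symmetric and $T_0$ is TT on $\gamma$, there is a trace-free packet with negligible divergence that has the same order, phase and leading amplitude on $\gamma$.
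\end{lemma}

\begin{proof}
A packet is Gaussian in three variables. This gives the $L^1$-bound and $\|T\|_{L^2}=O(\la^{m-3/4})$, with a gain of $\la^{-1/2}$ if $T_0=0$ on $\gamma$. The rest of (i) follows by integration by parts, as $d\varphi\neq0$.

The map $A\mapsto A(\xi^\sharp,\cdot)$ on trace-free symmetric tensors is onto for $\xi\neq0$. Indeed, its transpose is injective, because $\xi\odot\beta$ has rank at most two and so is not a non-zero multiple of $g$. We apply a smooth right inverse at $\xi=d\varphi$ and solve order by order. This proves (ii). For (iii), take the trace-free part of $T$ and remove its divergence by (ii). The leading amplitudes of both corrections vanish on $\gamma$.
\end{proof}

\subsection{The interaction in Minkowski space}
Let $g_0$ be the Minkowski metric, and let $\xi_1,\xi_2,\xi_3$ be pairwise independent null covectors with null sum $\xi_0$. Put $\xi_I=\sum_{i\in I}\xi_i$ and $\e^I=\prod_{i\in I}\e_i$, and calculate modulo $\e_1^2,\e_2^2,\e_3^2$. A \emph{formal wave} is a metric $g$ such that, with constant tensors $a_I$ and $r$,
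\[
g=g_0+\sum_I\e^Ia_Ie^{i\xi_I\cdot x},\qquad \Ric(g)=\e_1\e_2\e_3\,r\,e^{i\xi_0\cdot x}.
\]

\begin{lemma}\label{Mink}
There are tensors $A_0,\dots,A_3$, with $A_i$ TT for $\xi_i$, such that $\langle r,A_0\rangle\neq0$ for every formal wave with $a_i=A_i+\xi_i\odot\beta_i$, $i=1,2,3$.
\end{lemma}

\begin{proof}
We first show that $\langle r,A_0\rangle$ is the same for all these formal waves. The linearized Ricci tensor of $ae^{i\xi\cdot x}$ has the amplitude
\begin{equation}\label{linRic}
\tfrac12\langle\xi,\xi\rangle a-\xi\odot\big(a(\xi^\sharp,\cdot)-\tfrac12(\tr a)\xi\big).
\end{equation}
The formal diffeomorphism generated by $\e^I\beta^\sharp e^{i\xi_I\cdot x}$ preserves the class of formal waves and the tensor $r$. It adds $2i\,\xi_I\odot\beta$ to $a_I$, and it changes only those $a_J$ with $J\supset I$. So we may assume that two given formal waves have the same $a_i$.

Since $\xi_{ij}$ is not null, \eqref{linRic} shows that their $a_{ij}$ differ by a tensor $\xi_{ij}\odot\beta$. Hence these may be assumed equal as well. Finally, a change of $a_{123}$ changes $r$ by a tensor $\xi_0\odot\beta$, which is orthogonal to $A_0$.

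It remains to compute one example. The $\xi_i$ span a Lorentzian 3-space, so we may write $g_0=\bar g_0+dz^2$ with all $\xi_i$ independent of $dz$. We use the standard reduction by a space-like translation \cite{CB}. If $\bar g$ and $\psi$ do not depend on $z$, then $g=e^{-2\psi}\bar g+e^{2\psi}dz^2$ satisfies
\[
\Ric(g)=\Ric(\bar g)-2\,d\psi\otimes d\psi+(\square_{\bar g}\psi)(\bar g-e^{4\psi}dz^2).
\]
Put $s_{ij}=\langle\xi_i,\xi_j\rangle\neq0$ and
\[
\psi=\sum_i\e_ie^{i\xi_i\cdot x},\qquad
\bar g=\bar g_0-4\sum_{i<j}\e_i\e_j\,\frac{\xi_i\odot\xi_j}{s_{ij}}\,e^{i\xi_{ij}\cdot x}.
\]
The coordinates are harmonic for $\bar g$, and \eqref{linRic} gives $\Ric(\bar g)=2\,d\psi\otimes d\psi$. Moreover, $\square_{\bar g}\psi=\e_1\e_2\e_3\,\mathcal G e^{i\xi_0\cdot x}$ with
\[
\mathcal G=-4s_{12}s_{13}s_{23}\big(s_{12}^{-2}+s_{13}^{-2}+s_{23}^{-2}\big)\neq0.
\]
Thus $g$ is a formal wave with $a_i=2(dz^2-\bar g_0)$ and $r=\mathcal G(\bar g_0-dz^2)$. Let $n_i$ be a unit covector of the 3-space orthogonal to $\xi_i$, and put $A_i=2(dz^2-n_i^2)$. Then $a_i=A_i+\xi_i\odot\beta_i$ for some $\beta_i$, and $\langle r,A_0\rangle=-4\mathcal G$.
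\end{proof}

\subsection{The interaction on a general manifold}
Take the family of Lemma \ref{beams} with $\alpha_i=0$, on one of the manifolds. Let $h$ be the metric part of $v_{123}$. Let $y$ be a point off the three rays with $0<\bt(y)<t_0$, and let $\eta$ be a null covector at $y$. Let $\Gamma$ be the null bicharacteristic through $(y,\eta)$, and let $\gamma_0$ be its projection.

A point $q$ is \emph{resonant} for $(y,\eta)$ if it lies on all three rays, precedes $y$ on $\gamma_0$, and satisfies $(q,\sum_id\varphi_i(q))\in\Gamma$. A \emph{test packet} is a symmetric packet along $\gamma_0$ with $d\varphi(y)=-\eta$.

\begin{proposition}\label{inter}
(i) In $\{0\leq\bt\leq t_0\}$, the $v_I$ with $|I|\leq2$ are negligible off the rays. The family $v_{123}$ is tempered, and it is negligible outside the causal future of the common points of the three rays. Moreover,
\[
\|v_{123}\|_{H^1}=O(\la^{3/4}),\qquad \|v_{123}\|_{C^1}=O(\la^{9/4}).
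\]

(ii) If there is no resonant point, then $\int\langle h,T\rangle$ is negligible for all test packets $T$ supported close enough to $y$.

(iii) If there is exactly one resonant point, the $A_i$ can be chosen so that the following holds. Every neighborhood of $y$ supports a trace-free test packet $T$ of order $1$, with negligible divergence, for which $\int\langle h,T\rangle$ has a non-zero limit as $\la\to\infty$.
\end{proposition}

\begin{proof}
(i) We have $Pv_{ij}=-D^2\mathcal E(v_i,v_j)$. The right side is negligible away from the finitely many points where the two rays meet, and none of these is on $\Sigma$. At these points $d(\varphi_i+\varphi_j)$ is not null. Dividing by the principal symbol order by order, we find an approximate solution $e^{i\la(\varphi_i+\varphi_j)}\sum_{k\geq0}\la^{-k}a_{ij,k}$ supported near them. By Lemma \ref{beams} (ii) and the energy estimates, it differs negligibly from $v_{ij}$.

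It follows that, up to a negligible term,
\[
Pv_{123}=F=\la^2e^{i\la(\varphi_1+\varphi_2+\varphi_3)}(F_0+\la^{-1}F_1+\dots),
\]
with $F$ supported near the common points. There $F$ is Gaussian in all four variables, so its norm in $L^1_{\bt}H^{k-1}$ is $O(\la^{k-1/4})$. Hence $v_{123}$ and its first derivatives are $O(\la^{k-1/4})$ in $H^{k-1}$ on each time slice, for $k\geq1$. The $C^1$-bound follows from the inequality $\|\cdot\|_{L^\infty}^2\leq C\|\cdot\|_{H^1}\|\cdot\|_{H^2}$ in three dimensions. The remaining claim is the finite speed of propagation.

(ii) The semiclassical wave front set of $F$ consists at most of the points $(q,\sum d\varphi_i(q))$, with $q$ a common point. So it does not meet the part of $\Gamma$ before $y$. The family $v_{123}$ is tempered, and it is negligible near $\Sigma$. Since $P$ has a real scalar principal symbol, the semiclassical wave front set of $v_{123}$ is invariant under the bicharacteristic flow away from that of $F$, see \cite[App.\ E.4]{DZ}. Hence it does not contain $(y,\eta)$, which gives the claim.

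(iii) Let $q$ be the resonant point. Apply Lemma \ref{Mink} in $T_qM$ with $\xi_i=d\varphi_i(q)$. Choose the initial tensors so that the leading amplitudes of the beams at $q$ are $(A_i+\xi_i\odot\beta_i,0)$.

Put $u'=u+\sum_{|I|\leq2}\e^Iv_I$, so that $F=-\p_{123}\mathcal E(u')$. For $|I|\leq2$, the derivatives $\p_I$ of $H(g')$ and of equation \eqref{Ric} for $u'$ vanish. The scalar terms do not contribute to the coefficient of $\la^2$ at $q$, since the leading scalar amplitudes of the $v_i$ vanish there. Each term of the Ricci tensor contains exactly two derivatives. Hence the leading metric amplitudes of the $v_I$ at $q$, $|I|\leq2$, define a formal wave, and the metric part of $F_0(q)$ has the form $2r+\xi_0\odot\beta$. Thus $\langle F_0(q),(A_0,0)\rangle\neq0$.

Let $v_0$ be a beam for the transpose $P^t$ along $\gamma_0$, with phase $\varphi_0$ and $d\varphi_0(y)=-\eta$. By \eqref{P}, the first order part of $P^t$ acts only through the divergence of the metric component. So we can take the leading amplitude on $\gamma_0$ to be $(cA_0,0)$, with $A_0$ parallel and $c$ nowhere zero. Let $\chi$ be a function of $\bt$ that drops from $1$ to $0$ in a short interval around $\bt(y)$. Up to a negligible term,
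\[
\int\langle F,\chi v_0\rangle=\int\langle v_{123},[P^t,\chi]v_0\rangle.
\]

Consider the left side. At a common point other than $q$ in the support of $\chi$, either $v_0$ is negligible or the total phase is not stationary. Such points contribute negligibly. At $q$ the total phase vanishes to second order, and its imaginary part has a positive definite Hessian. By the method of stationary phase \cite[Sec.\ 7.7]{Ho}, the left side has a non-zero limit.

On the right side, $[P^t,\chi]v_0$ is a packet of order $1$. Its leading amplitude on $\gamma_0$ is a multiple of $(A_0,0)$. Discard its scalar part, and modify its metric part by Lemma \ref{packets} (iii). By (i) and Lemma \ref{packets} (i), the integral changes by $O(\la^{3/4}\la^{-5/4})$.
\end{proof}

\section{Observations by links and by the reading}\label{S4}

\subsection{A link acts as a receiver}
In the next lemma the same labels $\nu_i$, with different base points, and the same numbers $\kappa_i$ are used in $M_a$ and in $M_b$.

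\begin{lemma}\label{receiver}
Let $\Theta$ be the map of a link from $\Z_a$ to $\Z_b$, defined near $(f,y)$. Assume that $y$ and $\Theta^f(y)$ are off the three rays. If $(y,\eta)$ has exactly one resonant point in $M_a$, then $\Theta^f_*(y,\eta)$ has a resonant point in $M_b$.
\end{lemma}

\begin{proof}
Take $f(\e)$ and $T$ from Proposition \ref{inter} (iii). Identify neighborhoods of $y$ and $\Theta^f(y)$ by $\Theta^f$, and choose coordinates there. By Lemma \ref{link}, there are functions $\omega_\e$ such that
\[
g_a^{f(\e)}=e^{-2\omega_\e}(\Theta^{f(\e)})^*g_b^{f(\e)},
\]
and $X_I=\p_I\Theta^{f(\e)}$ is tempered. Let $h_{a,I}$ and $h_{b,I}$ be the derivatives $\p_I$ of the two metrics. Differentiation gives
\begin{equation}\label{gauge}
h_{a,I}-e^{-2\omega_0}h_{b,I}=\Lie_{X_I}g_a+2(X_I\omega_0-\p_I\omega)g_a+r_I.
\end{equation}
Here $r_I$ is a polynomial, with smooth coefficients, in $X_J$, $\p_J\omega$, $h_{b,J}$ and their derivatives, for $J\subsetneq I$.

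Near $y$, the families $h_{a,I}$ and $h_{b,I}$ with $|I|\leq2$ are negligible. The operator taking $X$ to the trace-free part of $\Lie_Xg_a$ has an injective symbol. By interior elliptic estimates and induction, $X_I$ and $\p_I\omega$ are slow near $y$ for $|I|\leq2$. Hence $r_{123}$ is slow.

Pair \eqref{gauge} for $I=\{1,2,3\}$ with $T$. The right side gives a negligible term, since $T$ is trace-free and has negligible divergence. If there were no resonant point in $M_b$, the term with $h_{b,123}$ would be negligible by Proposition \ref{inter} (ii). This contradicts Proposition \ref{inter} (iii).
\end{proof}

\begin{proposition}\label{norefocus}
If $z,z'\in\Z_a$ and $z\sim z'$, then $z=z'$. Consequently, the vertex of a generic configuration in $M_a$ is the only common point of its rays in $\{0\leq\bt\leq t_0\}\subset M_a$.
\end{proposition}

\begin{proof}
Suppose that a link from $\Z_a$ to $\Z_a$ moves some point. We shrink its domain so that it moves every point. Choose a generic configuration whose three incoming directions and outgoing direction all lie in this domain. Let $\Gamma$ be the bicharacteristic through $(q,\xi_0)$, and let $\gamma_0$ be its projection.

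List, in their order along $\gamma_0$, the common points $q_1,q_2,\dots$ of the rays at which $\sum\kappa_i\dot\gamma_i^\flat$ lies on $\Gamma$. The vertex is on this list. By Lemma \ref{link} (i), applied to all four directions, so is its image under the given link. Hence the list has at least two elements.

By Lemma \ref{generic} there are links whose maps $\Theta_k$ take $q$ to $q_k$ and carry each $\xi_i$ to $\kappa_i\dot\gamma_i^\flat$. So they carry $\xi_0$ to a point of $\Gamma$. Conformal maps preserve null bicharacteristics. Therefore $\Theta=\Theta_1\circ\Theta_2^{-1}$ carries $\Gamma$ near $q_2$ to $\Gamma$ near $q_1$, and it preserves the time orientation.

Take $(y,\eta)\in\Gamma$ with $y$ slightly before $q_2$. Its only resonant point is $q_1$. But $\Theta(y)$ lies before $q_1$, so $\Theta_*(y,\eta)$ has no resonant point. This contradicts Lemma \ref{receiver}. The second claim follows from Lemma \ref{generic} (ii) with $b=a$.
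\end{proof}

\subsection{Steering the observer}
Let $\be=(x,r,e_0,e_1)$ consist of $x\in B$, $r\in\R$ and two vectors at $x$. We assume that it is close to $\hat\be=(p^-,0,\dot{\hat\mu}(0),\hat e(0))$. For $f\in\C$, orthonormalize $e_0,e_1$ with respect to $g_j^f$. Let $\mu_j:[r,\ell]\to M_j$ be the geodesic with $\mu_j(r)=x$ and $\dot\mu_j(r)=e_0$. We call it the \emph{world line} of $(f,\be)$. Transport $e_0,e_1$ in parallel along it and put
\[
y_j(f,\be)=\mu_j(\ell),\qquad m_j(f,\be)=R(e_1,e_0,e_0,e_1)|_{\mu_j(\ell)}.
\]
By following geodesics backwards, we see that small changes of $\be$ produce all nearby final points and all nearby final orthonormal pairs.

\begin{lemma}\label{steer}
After $\C$ is made smaller, $m_1(f,\be)=m_2(f,\be)$ for all $f\in\C$ and all $\be$ in a neighborhood of $\hat\be$.
\end{lemma}

\begin{proof}
Complete $e_0,e_1$ to an orthonormal frame that depends continuously on $(f,\be)$. Consider the map that identifies the Fermi coordinates of $\hat g$ along $\hat\mu$ with those of $g^f$ along the slightly extended world line. In a fixed neighborhood of $p^-$ it tends smoothly to the identity as $(f,\be)\to(\hat f,\hat\be)$. By a cut-off we obtain a diffeomorphism $\chi$ that is supported in $W_0$ and equals this map in a fixed neighborhood $W_1$ of $p^-$. Along $\hat\mu\cap W_1$, the metrics $\chi^*g^f$ and $\hat g$ have the same 1-jet.

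Let $\rho(x^0)$ equal $1$ for $x^0\geq-\tau/2$ and $0$ for $x^0\leq-\tau$, where $\tau>0$ is fixed and small. Define
\[
u_j=\chi^*u_j^f\ \text{ in }\{\bt\geq0\},\qquad
u_j=\hat u+\rho\,(\chi^*u^f-\hat u)\ \text{ in }W_0\cap\{\bt\leq0\},
\]
and $u_j=\hat u_j$ elsewhere. Define $\F$ by \eqref{E}. By finite speed of propagation these are experiments. They agree in $W^-$, and they tend to $\hat u$ there as $(f,\be)\to(\hat f,\hat\be)$.

Along the part of $\hat\mu$ in $\{\bt\leq0\}$, the new metric has the 1-jet of $\hat g$. So the observer follows $(\hat\mu,\hat e)$ up to $p^-$, and after that the preimage under $\chi$ of the world line. Thus $m(u_j)=m_j(f,\be)$, and the hypothesis of Theorem \ref{main} applies.
\end{proof}

\begin{lemma}\label{reading}
Consider a generic configuration in $M_1$ whose outgoing geodesic passes through $y_1(f,\be)$. Assume that in both manifolds the world line of $(f,\be)$ misses the three rays. Then the three rays of $M_2$ have a common point in $J^-(y_2(f,\be))$.
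\end{lemma}

\begin{proof}
Let $y=y_1(f,\be)$, and let $(y,\eta)$ lie on the bicharacteristic through $(q,\xi_0)$. By Proposition \ref{norefocus}, it has exactly one resonant point. Take $f(\e)$, $h$ and $T$ in $M_1$ from Proposition \ref{inter} (iii).

Suppose that the claim is false. By Proposition \ref{inter} (i), all $v_I$ on $M_2$ are then negligible near the world line. So $\p_{123}m_2(f(\e),\be')$ is negligible, uniformly for $\be'$ near $\be$. By Lemma \ref{steer}, the same holds for $m_1$.

On $M_1$ the $v_I$ with $|I|\leq2$ are negligible near the world line. The equations for geodesics and parallel transport involve only first derivatives of the metric. Hence, with $DR$ denoting the linearized curvature tensor,
\[
\p_{123}m_1(f(\e),\be')=DR(h)(e_1',e_0',e_0',e_1')|_{y_1(f,\be')}+O(\|h\|_{C^1}+1).
\]
An algebraic curvature tensor is determined by its sectional values on an open set of planes. We conclude that $DR(h)=O(\la^{9/4})$ uniformly near $y$.

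Let $n$ be a vector field with $d\varphi(n)=1$ on $\gamma_0$, where $\varphi$ is the phase of $T$. By Lemma \ref{packets} (i),
\[
\la^{-2}\int DR(h)_{abcd}\,T^{ac}n^bn^d=O(\la^{-2}\la^{9/4}\la^{-1/2})=O(\la^{-1/4}).
\]
Up to a sign and terms of order zero, $2DR(h)_{abcd}$ equals
\[
\nabla_b\nabla_dh_{ac}+\nabla_a\nabla_ch_{bd}-\nabla_b\nabla_ch_{ad}-\nabla_a\nabla_dh_{bc}.
\]
Integrate by parts twice. Since $T_0$ is TT on $\gamma_0$, only the first term contributes to the leading amplitude on $\gamma_0$. By the $H^1$-bound for $h$ and Lemma \ref{packets} (i), the above integral equals $\pm\frac12\int\langle h,T\rangle+O(\la^{-1/2})$. Hence $\int\langle h,T\rangle\to0$, which is a contradiction.
\end{proof}

\section{Determination of the fields in the diamond}\label{S5}

\subsection{Propagation of links to the past}
Let $\T_1\subset\Z_1$ be the open set of points that are linked to a point of $\Z_2$, and define $\T_2$ likewise. By Proposition \ref{norefocus}, the \emph{partner} $z'=(f,\nu,\sigma(z))$ of $z\in\T_1$ is unique. So $z\mapsto z'$ is a homeomorphism $\T_1\to\T_2$. Since $u_1^f=u_2^f$ in $W_0$, points with small $s$ belong to $\T_1$, with $\sigma=s$ and $\Theta=\mathrm{id}$. Put
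\[
\V_j=\{(f,\nu,s)\in\Z_j:\ (f,\nu,s_*)\in\T_j\text{ for some }s_*>s\}.
\]
This set is open and contains $\T_j$.

\begin{lemma}\label{back}
Consider a generic configuration in $M_1$. Suppose that its outgoing geodesic lies on the ray with label $\nu_0$, and that $z_*=(f,\nu_0,s_*)\in\T_1$ comes after the vertex. Then $z_1,z_2,z_3\in\T_1$, their partners have a common image $q'$ under $E_2$, and $\bt(q')\leq\bt(E_2(z_*'))$.
\end{lemma}

\begin{proof}
We have $\nu_0\neq\nu_i$. After decreasing $s_*$ slightly, the points $E_1(z_*)$ and $E_2(z_*')$ are off the three rays. By Proposition \ref{norefocus} and Lemma \ref{receiver}, the rays of $M_2$ have a common point before $E_2(z_*')$. Now apply Lemma \ref{generic} (ii).
\end{proof}

\begin{corollary}\label{cor}
(i) Let $z_1,z_2,z_3\in\Z_1$ be different points with the same $f$ and the same image under $E_1$, and let $z_1\in\V_1$. Then this triple is a limit of such triples in $\T_1$ whose partners have a common image under $E_2$. In particular, $\T_1$ is dense in $\V_1$.

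(ii) For fixed $(f,\nu)$, the function $\sigma$ is increasing in $s$.
\end{corollary}

\begin{proof}
For (i), choose an outgoing direction on the circle through the three directions, so close to the first one that it belongs to $\V_1$. Approximate by generic configurations and use Lemma \ref{back}.

For (ii), let $z=(f,\nu,s)$ and $z_*=(f,\nu,s_*)$ be in $\T_1$, with $s<s_*$. Apply Lemma \ref{back} to generic configurations all four of whose directions tend to $z$. In the limit, $\bt(E_2(z'))\leq\bt(E_2(z_*'))$.
\end{proof}

Let $\T_j(f,\nu)$ and $\V_j(f,\nu)$ denote the corresponding sets of parameters $s$. The latter is an open interval with left end point $0$.

\begin{lemma}\label{full}
For a dense set of pairs $(f,\nu)$ we have $\T_1(f,\nu)=\V_1(f,\nu)$.
\end{lemma}

\begin{proof}
Let $J$ be an open interval with rational end points. By Corollary \ref{cor} (i), the pairs for which $J$ meets $\V_j(f,\nu)$ but not $\T_j(f,\nu)$ form a nowhere dense set. By Baire's theorem, there is a dense set of pairs for which $\T_j(f,\nu)$ is dense in $\V_j(f,\nu)$ for both $j$. Fix such a pair.

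The function $\sigma$ is an increasing bijection between dense subsets of two intervals. So it extends to a homeomorphism $\bar\sigma:\V_1(f,\nu)\to\V_2(f,\nu)$. Let $z=(f,\nu,s)\in\V_1$, and take $s_-<s<s_+$ with $s_\pm\in\T_1(f,\nu)$. For $\tilde z=(\tilde f,\tilde\nu,\tilde s)\in\T_1$ near $z$, monotonicity gives
\[
\sigma(\tilde f,\tilde\nu,s_-)\leq\sigma(\tilde z)\leq\sigma(\tilde f,\tilde\nu,s_+).
\]
Hence $\sigma(\tilde z)\to\bar\sigma(s)$ as $\tilde z\to z$ in $\T_1$.

Choose a short compact interval $J$ around $\bar\sigma(s)$, and a neighborhood $\mathcal N\subset\V_1$ of $z$, with two properties. First, $\sigma(\mathcal N\cap\T_1)\subset J$. Second, two segments $\gamma_2^{\tilde f,\tilde\nu}(J)$ with the same $\tilde f$ and different labels from $\mathcal N$ meet at most once. The latter holds because short geodesics are determined by their end points, uniformly in $\tilde f$.

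Fix $\tilde f$ and a point $q$, and consider the segments that belong to the elements of $\mathcal N$ over $(\tilde f,q)$. By Corollary \ref{cor} (i) and the compactness of $J$, any three of them have a common point. Since two of them meet at most once, all of them pass through a single point. Its parameter in $J$ depends continuously on the element of $\mathcal N$, by compactness and uniqueness. This defines a link on $\mathcal N$, so $z\in\T_1$.
\end{proof}

\subsection{The conformal factor and the scalar fields}
Pull-backs by $E_j$ are taken with $f$ fixed.

\begin{proposition}\label{iso}
We have $\sigma(f,\nu,s)=s$ on $\T_1$. Hence $\T_1=\T_2$ and $\V_1=\V_2=:\V$. On $\V$ we have $E_1^*u_1^f=E_2^*u_2^f$. If $z\in\V$ and $\tilde z\in\Z_1\cap\Z_2$ have the same $f$, then $E_1(z)=E_1(\tilde z)$ if and only if $E_2(z)=E_2(\tilde z)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $(f,\nu)$ be as in Lemma \ref{full}, let $s_1\in\V_1(f,\nu)$, and put $\gamma=\gamma_1^{f,\nu}|_{[0,s_1]}$. The segment is embedded and partners are unique. So the maps of the links patch together to conformal maps $\Theta^{\tilde f}$ in a neighborhood of $\gamma$, for $\tilde f$ near $f$. They equal the identity near $\gamma(0)$. We identify the two sides by $\Theta^f$ and write $g_2=e^{2\omega}g_1$.

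Use Lemma \ref{beams} to send one beam along $\gamma$, with $\kappa=1$. Let $(h_j,\psi_j)$ be the linearized solution on $M_j$. The eikonal equation is conformally invariant, so the two phases have the same Taylor series along $\gamma$. We may take them to be the same function $\varphi$. As in \eqref{gauge},
\begin{equation}\label{lin}
h_1-e^{-2\omega}h_2=\Lie_Xg_1+\rho g_1
\end{equation}
for some function $\rho$, where $X=\p_\e\Theta^{f(\e)}$ is tempered. We test with packets of order $0$ and phase $-\bar\varphi$. For $G$ with small support, $\la^{3/2}\int e^{-2\la\operatorname{Im}\varphi}G$ tends to the integral of $G$ along $\gamma$ with a positive weight.

{\bf Step 2.} Take $\alpha=0$, and take $A$ with non-zero restriction to the screen space $\dot\gamma^\perp/\dot\gamma$. Pair \eqref{lin} with the packets of Lemma \ref{packets} (iii). The right side gives a negligible term. So the leading amplitudes $c_1A^{(1)}$ and $e^{-2\omega}c_2A^{(2)}$ agree on the screen spaces, where $A^{(j)}$ is the $g_j$-parallel transport of $A$. The $g_1$-norm of $e^{-2\omega}A^{(2)}$ on the screen equals the $g_2$-norm of $A^{(2)}$, which is constant. Hence $|c_1|=|c_2|$.

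On the other hand, $e^{2\omega}\square_{g_2}\varphi=\square_{g_1}\varphi+2\langle d\omega,d\varphi\rangle_{g_1}$. So \eqref{transport} gives $c_2=e^{-\omega}c_1$. Therefore $\omega=0$ on $\gamma$.

By Lemma \ref{link} (i), $\Theta^f$ then preserves $\dot\gamma$, so that $\sigma=s$ on this ray. By density and continuity, $\sigma=s$ on all of $\T_1$. Every link from $\Z_1$ to $\Z_2$ therefore preserves both $\dot\gamma$ and $\dot\gamma^\flat$. Hence its maps $\Theta^f$ are isometries.

{\bf Step 3.} Now take $A=0$ and $\alpha\in\R^L$. By Step 2, \eqref{lin} reads $h_1-h_2=\Lie_Xg$, where $g=g_1=g_2$. Isometries preserve the Ricci tensor. Differentiating this fact and using \eqref{Ric}, we get
\[
2\sum_l\big(d\phi_{1,l}\odot d\psi_{1,l}-d\phi_{2,l}\odot d\psi_{2,l}\big)=\Lie_X\Ric(g)+r,
\]
where $r$ is linear and of order zero in $(h_j,\psi_j)$.

Pair this with an arbitrary symmetric packet $T$ of order $0$. The term $r$ gives $O(\la^{-3/2})$. The term $\Lie_X\Ric(g)$ gives the pairing of $X$ with a packet of order $1$. By Lemma \ref{packets} (ii) this is, up to a negligible term, the pairing of $\Lie_Xg=h_1-h_2$ with a packet of order $0$. So it is also $O(\la^{-3/2})$.

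Hence the coefficient of $\la^{-1/2}$ on the left side vanishes. Since $\psi_1$ and $\psi_2$ have the same leading amplitude $c\alpha$, this means that
\[
\dot\gamma^\flat\odot\sum_l\alpha_l\,d(\phi_{1,l}-\phi_{2,l})=0\quad\text{on }\gamma.
\]
Thus $d\phi_1=d\phi_2$ on $\gamma$. As $\phi_1=\phi_2$ at $\gamma(0)$, we get $\phi_1=\phi_2$ on $\gamma$.

We have proved $E_1^*u_1^f=E_2^*u_2^f$ on a dense subset of $\V$, and so on $\V$. The last claim follows from Corollary \ref{cor} (i) and $\sigma=s$.
\end{proof}

\subsection{The illuminated part of the background}
So far we have not shown that $\V$ reaches far from the source. This is where the reading is used. Put $\hat E_j(\nu,s)=\gamma_j^{\hat f,\nu}(s)$ and
\[
Z_j=\{(\nu,s):\ s>0,\ \hat E_j(\nu,s)\in I^-(p_j^+)\},\qquad \Omega_j=\hat E_j(Z_j).
\]

\begin{proposition}\label{Omega}
We have $Z_1=Z_2$. There is a diffeomorphism $\Theta:\Omega_1\to\Omega_2$ with $\Theta\circ\hat E_1=\hat E_2$ and $\Theta^*\hat u_2=\hat u_1$.
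\end{proposition}

\begin{proof}
Let $(\hat\nu,s)\in Z_1$, and choose $f\in\C^*$ close to $\hat f$. The rays that meet a given curve form a three-parameter family, while the space of labels has dimension five. So there is $\nu$ arbitrarily close to $\hat\nu$ whose rays miss the world lines of $(f,\hat\be)$ in both manifolds.

The point $E_1(f,\nu,s)$ lies in $I^-(y_1(f,\hat\be))$. At a parameter larger than $s$ the ray reaches a point $q$ on the boundary of this set. A null geodesic joins $q$ to $y_1(f,\hat\be)$. Choose a configuration at $q$ with this outgoing geodesic and with incoming labels so close to $\nu$ that their rays still miss both world lines.

Perturb it to a generic configuration, with points $z_i=(\tilde f,\nu_i,s_i)$ and $s_1>s$. Move $\hat\be$ slightly to $\be$ so that $y_1(\tilde f,\be)$ lies on the new outgoing geodesic. By Lemmas \ref{reading} and \ref{generic} and Proposition \ref{iso}, we have $z_1\in\T_1$ and $E_2(z_1)\in J^-(y_2(\tilde f,\be))$. Hence
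\[
(\tilde f,\nu_1,s)\in\V,\qquad E_2(\tilde f,\nu_1,s)\in J^-(y_2(\tilde f,\be)).
\]

Let all the perturbations tend to zero. Then $(\tilde f,\nu_1)\to(\hat f,\hat\nu)$ and $y_2(\tilde f,\be)\to p_2^+$. The rays of $M_2$ stay in a compact set up to the parameter $s$, and a subsequence of the causal geodesics from $E_2(\tilde f,\nu_1,s)$ to $y_2(\tilde f,\be)$ converges. So $\hat E_2(\hat\nu,s)$ is defined and lies in $J^-(p_2^+)$. Since $Z_1$ is open and $\hat E_2$ is an open map, the point lies in $I^-(p_2^+)$. Thus $Z_1\subset Z_2$, and by symmetry $Z_1=Z_2$.

We have also shown that $\{\hat f\}\times Z_1$ lies in the closure of $\V$. So $\hat E_1^*\hat u_1=\hat E_2^*\hat u_2$ by Proposition \ref{iso}. Suppose that two points of $Z_1$ have the same image under $\hat E_1$. Approximate the first one by points of $\V$. As $\hat E_1$ is a submersion, the second one can be approximated by points with the same $f$ and the same image under $E_1$. By Proposition \ref{iso} and continuity, the two points have the same image under $\hat E_2$. By symmetry, the submersions $\hat E_1$ and $\hat E_2$ have the same fibers. This defines $\Theta$.
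\end{proof}

\subsection{Proof of Theorem \ref{main}}
Only the backgrounds appear below. Put
\[
D_j=I^+(B)\cap I^-(p_j^+),\qquad C_j=\{x\in D_j:\ B\not\subset J^-(x)\}.
\]
Both sets are open and causally convex, hence globally hyperbolic, and $C_j$ is a past set in $D_j$. A causal curve from $B$ enters $I^+(B)$ at once, so $\Omega_j\subset D_j$. The points of $D_j$ near a point of $B\cap I^-(p_j^+)$ lie on short rays, and $\Theta$ is the identity there.

{\bf Step 1.} We show that $C_j\subset\Omega_j$ and $\Theta(C_1)=C_2$. For $x\in C_j$, the connected set $B$ meets both $I^-(x)$ and its complement. So it meets $\p I^-(x)$, and $x$ lies on a ray.

Let $x\in C_1$ and $b'\in B\setminus J^-(x)$. Let $\alpha$ be a time-like curve from some $b\in B$ to $x$. Apart from $b$ it lies in $C_1$, and $\Theta\circ\alpha$ is a time-like curve from $b\notin J^+(b')$ to $\Theta(x)$. If $\Theta(x)\in J^+(b')$, this curve meets $\p I^+(b')$, and hence a ray with base point $b'$. Then $\alpha$ meets the ray of $M_1$ with the same label. This gives $b'\in J^-(x)$, a contradiction. So $\Theta(C_1)\subset C_2$, and equality follows by symmetry.

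{\bf Step 2.} We show that a Cauchy surface of $C_j$ is a Cauchy surface of $D_j$. Since $C_j$ is a past set, it suffices to show that each inextendible time-like curve in $D_j$ meets $C_j$.

To the past such a curve stays in a compact set. So it has a past end point $x_0$, and $x_0\notin I^+(B)$. If the curve missed $C_j$, then $B\subset J^-(x_0)$, as the causal relation is closed. But then a non-constant causal curve joins $B$ to $x_0$, so $x_0\in I^+(B)$. This is a contradiction.

{\bf Step 3.} Let $S_1$ be a smooth space-like Cauchy surface of $C_1$, and let $S_2=\Theta(S_1)$. Then $D_1$ and $D_2$ are globally hyperbolic developments of the same initial data. By the theorem of Choquet-Bruhat and Geroch, any two such developments embed in a common one, by maps that preserve the fields and the initial surface. See \cite{CBG}, and \cite{Ri} for scalar fields; the number of fields plays no role.

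Let $\iota_j:D_j\to\tilde M$ be these embeddings, and let $\tilde S=\iota_j(S_j)$. The isometries $\iota_1$ and $\iota_2\circ\Theta$ have the same 1-jet on $S_1$, so they agree on $C_1$. In particular, the geodesics $\iota_j\circ\hat\mu_j|_{(0,\ell)}$ agree for small parameters. Hence they are the same geodesic $\tilde\mu$.

We claim that
\[
\iota_j(D_j)=\iota_j(C_j)\cup\big(I^+(\tilde S)\cap I^-(\tilde\mu)\big).
\]
A point of $D_j\setminus C_j$ lies in the future of $S_j$ and in the past of some $\hat\mu_j(s)$ with $s<\ell$. This gives one inclusion. Conversely, a past-directed time-like curve from $\tilde\mu$ cannot leave $\iota_j(D_j)$ before it reaches $\tilde S$, because $S_j$ is a Cauchy surface of $D_j$. This gives the other inclusion.

The right side does not depend on $j$. So $\Psi=\iota_2^{-1}\circ\iota_1$ is a diffeomorphism $D_1\to D_2$ with $\Psi^*\hat u_2=\hat u_1$, and it is the identity near $p^-$. The set $I(p^-,p_j^+)$ consists of the points reached by time-like curves in $D_j$ that issue from $p^-$. Hence $\Psi$ maps the first diamond onto the second. \qed

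\appendix
\section{Sources satisfying the constraint equations}\label{App}

Here we prove Proposition \ref{sources}. Localized deformations of data without symmetries go back to \cite{CS,CD}. The use of Bogovski\u{\i} operators for the constraints follows \cite{MOT}. The second order obstruction caused by symmetries is classical \cite{FMM}, and oscillating data are used to control the charges in \cite{CR}, see also \cite{MOT}.

\subsection{Solutions with prescribed support}
Let $\mathsf g$, $K$ and $n$ be the induced metric, the second fundamental form and the unit normal of $\Sigma$. We use the variables $d=(a,\pi,\phi,p)$, where
\[
a^{ij}=(\det\mathsf g)\,\mathsf g^{ij},\qquad
\pi^{ij}=(\det\mathsf g)^{1/2}\big(K^{ij}-(\tr K)\mathsf g^{ij}\big),\qquad p=n\phi.
\]
The constraints state that $G(n,\cdot)=0$, where $G=\Ein(g)-\mathbf T$. After multiplication by an invertible matrix depending on $\mathsf g$, they become semilinear:
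\begin{equation}\label{Phi}
\Phi(d)=\Phi_0d+F(a,\p a,\pi,\phi,\p\phi,p),\qquad \Phi_0d=(\p_i\p_ja^{ij},\,\p_j\pi^{ij}),
\end{equation}
with a smooth function $F$. For $s\geq2$ let $\X^s=H^{s+2}\times H^{s+1}\times H^{s+2}\times H^{s+1}$ and $\Y^s=H^s$, all with supports in $\overline B$. For smooth $d$, the map $\zz\mapsto F(d+\zz)-F(d)$ is smooth from $\X^s$ to $\Y^{s+1}$, as long as $a$ stays positive definite.

The Bogovski\u{\i} operator $\mathcal B$ maps $H^s$ to $H^{s+1}$ for all $s$ and preserves supports in $\overline B$. It satisfies $\p_j\mathcal B^jw=w-\vartheta\int w$, where $\vartheta\in C_0^\infty(B)$ has integral one, see \cite{CM}. For $w=(w^0,w^i)$ put $A^{ij}=\mathcal B^jw^i$ and $C^{ijk}=\mathcal B^k(A^{ij}-A^{ji})$. Define $Sw=(a,\pi,0,0)$ by
\[
a^{ij}=\tfrac12(\mathcal B^i\mathcal B^j+\mathcal B^j\mathcal B^i)w^0,\qquad
\pi^{ij}=\tfrac12(A^{ij}+A^{ji})+\tfrac12\p_k(C^{ikj}+C^{jki}).
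\]
Then $S:\Y^s\to\X^s$ is bounded, and $\Phi_0S-\mathrm{Id}$ has finite rank and smooth range.

Let $d\in\hat d+\X$ solve the constraints and let $D=D\Phi(d)$. The operator $DS-\mathrm{Id}$ gains one derivative, so $DS$ is Fredholm of index zero on $\Y^2$. Hence $D\X^2$ is closed and has a finite dimensional complement $Y_0\subset\Y$. The cokernel of $DS$ is spanned by elements of $D\X+Y_0$. So, after changing $S$ by a finite rank operator with smooth range, we find $\Pi:\Y^2\to Y_0$ such that $DS+\Pi$ is invertible on $\Y^2$. It is then invertible on every $\Y^s$.

By the implicit function theorem, the equation
\begin{equation}\label{LS}
\Phi(d+\zz+Sw)+\Pi w=0
\end{equation}
has a unique small solution $w=w(\zz)\in\Y^2$ for small $\zz\in\X^2$. The equation says that $w+\Phi_0\zz$ is the value at $(\zz,w)$ of a map that is smooth from $\X^s\times\Y^s$ to $\Y^{s+1}$. By induction, $w$ is smooth from $\X^s$ to $\Y^s$ for every $s$.

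Let $\mathcal R$ be the set of solutions $d$ for which $D:\X^2\to\Y^2$ is onto. It is relatively open. For $d\in\mathcal R$ we have $\Pi=0$, and $S$ and $w$ have the required properties. It remains to show that $\hat d$ lies in the closure of $\mathcal R$.

\subsection{Reduction to a quadratic map}
From now on $d=\hat d$. Put $\Xi(\zz)=\hat d+\zz+Sw(\zz)$. By \eqref{LS}, $\Phi\circ\Xi$ has values in $Y_0$. Hence $D\Xi(0)=\mathrm{Id}-S(DS+\Pi)^{-1}D$ is a projection onto $\ker D$ that preserves smoothness.

Let $\mathfrak k$ be the annihilator of $D\X^2$. Its elements are distributions $X=(X_0,X_i)$ in $B$ with $D^*X=0$. We may assume that $\mathfrak k\neq0$, since otherwise $\hat d\in\mathcal R$. The $a$-component of $D^*X$ is $\p_i\p_jX_0$ plus terms of order at most one. The $\pi$-component is $-\frac12(\p_iX_j+\p_jX_i)$ plus terms of order zero. Elliptic bootstrapping gives the following fact.
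\begin{equation}\label{reg}
\begin{gathered}
\text{If these two components are locally in }H^{r-2}\text{ and }H^{r-1},\\
\text{then }X\text{ is locally in }H^r.
\end{gathered}
\end{equation}
In particular, the elements of $\mathfrak k$ are smooth in $B$. We identify them with vector fields $X=Nn+Y$ along $B$, so that the pairing with the linearized constraints is the linearization of $\int_BG(n,X)$.

These fields are symmetries, by the argument of Moncrief \cite{Mo}. The constraints are the Hamiltonian of the system. So $D^*X=0$ says that $\Lie_X\hat u$ induces zero geometric data on $B$, for any extension of $X$. Choose the normal derivative of $X$ so that $\Lie_X\hat g$ does not change the lapse and the shift, and extend $X$ by the wave equation $DH(\Lie_X\hat g)=0$. Then $\Lie_X\hat u$ solves the linearized reduced equations with zero Cauchy data. So it vanishes in the domain of dependence of $B$.

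Define a symmetric bilinear map $Q:\ker D\times\ker D\to\mathfrak k^*$ by
\[
Q(\zz,\zz')(X)=\langle X,D^2\Phi(\hat d)(\zz,\zz')\rangle.
\]
Since $D\zz=0$ and $D^*X=0$, it does not depend on the choice of the variables or on the matrix by which the constraints were multiplied. Call $\zz\in\ker D$ a \emph{regular zero} if $Q(\zz,\zz)=0$ and $Q(\zz,\cdot)$ is onto $\mathfrak k^*$.

\begin{lemma}
If $Q$ has a regular zero in $\X^2$, then $\hat d$ lies in the closure of $\mathcal R$.
\end{lemma}

\begin{proof}
The zero is already regular for the restriction of $Q$ to some finite dimensional subspace $Z\subset\ker D$. Regular zeros persist under $C^1$-small perturbations, and smooth elements are dense in $\ker D$. So we may assume that $Z\subset\X$.

Let $\beta(\zz)\in\mathfrak k^*$ be the restriction of $\Phi(\Xi(\zz))$ to $\mathfrak k$. On $Z$, the maps $\e^{-2}\beta(\e\zz)$ converge locally in $C^1$ to $\frac12Q(\zz,\zz)$. So they have a bounded family of regular zeros $\zz_\e$ for small $\e>0$.

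The restriction map $Y_0\to\mathfrak k^*$ is bijective. Hence $d_\e=\Xi(\e\zz_\e)$ solves the constraints, and the range of $D\Phi(d_\e)$ contains $Y_0$. Since $D\Phi(d_\e)S+\Pi$ is invertible, $D\Phi(d_\e)$ is onto. Finally, $d_\e\to\hat d$ in $C^\infty$.
\end{proof}

The next two lemmas finish the proof of Proposition \ref{sources}.

\subsection{Existence of a regular zero}

\begin{lemma}
Under Assumption K the map $Q$ has a regular zero.
\end{lemma}

\begin{proof}
Let $\zeta\neq0$ be a constant covector on $B$. Let $A$ be a real symmetric tensor field with small support in $B$ that is TT for $\zeta$ with respect to $\mathsf g$. Vary $(\mathsf g,K)$ by
\[
h=\la^{-1}A\cos(\la x\cdot\zeta)+O(\la^{-2}),\qquad
k=\pm\tfrac12|\zeta|A\sin(\la x\cdot\zeta)+O(\la^{-1}).
\]
The symbol of $\Phi_0$ is onto and annihilates the leading terms. So the lower order oscillating terms can be chosen, with the same support, to make the linearized constraints negligible. Applying $D\Xi(0)$ changes the variation negligibly and gives $\zz_\la\in\ker D$.

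Up to terms that tend weakly to zero, the quadratic parts of $G(n,n)$ and $G(n,\p_i)$ are $-\frac18|\nabla h|^2-\frac12|k|^2$ and, with a sign fixed by conventions, $\frac12\langle k,\nabla_ih\rangle$. With the appropriate sign of $k$ we get
\[
\lim_{\la\to\infty}Q(\zz_\la,\zz_\la)(X)=-\frac14\int_B|A|^2|\zeta|\,\big(N|\zeta|+\zeta(Y)\big).
\]

The functionals $X\mapsto(N|\zeta|+\zeta(Y))(x)$, $x\in B$, generate $\mathfrak k^*$ as a convex cone. Otherwise some $X\neq0$ would satisfy $N\geq|Y|$ on $B$. Its Killing extension has a constant product with the velocity of each null geodesic. So it would be causal or zero throughout the domain of dependence of $B$, contrary to Assumption K.

Finitely many of these functionals already generate $\mathfrak k^*$ as a cone, and this property is stable under perturbations. So we can choose finitely many oscillations $\zz_{\la,i}$, with disjointly supported tensors $A$, whose limits $Q_i\in\mathfrak k^*$ generate $\mathfrak k^*$ as a cone. As $\la\to\infty$, the quadratic map
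\[
c\longmapsto Q\Big(\sum c_i\zz_{\la,i},\sum c_i\zz_{\la,i}\Big)
\]
converges to $\sum c_i^2Q_i$. The latter has a zero with all $c_i>0$, and this zero is regular because the $Q_i$ span $\mathfrak k^*$. It persists for large $\la$.
\end{proof}

\begin{lemma}
Under Assumption $\mu$-LS the map $Q$ has a regular zero.
\end{lemma}

\begin{proof}
Choose finitely many different points $x_i\in B$ and null covectors $\xi_i$ at them such that the functionals $X\mapsto\xi_i(X(x_i))$ span $\mathfrak k^*$. On the null geodesic of $\xi_i$, slightly before $x_i$, place a small source given by Assumption $\mu$-LS. Take the 2-surface to be a section of a small light cone, and take a principal symbol with zero tensor part and non-zero scalar part.

The resulting families of solutions induce data on $\Sigma$ that satisfy the constraints. Their derivatives $\zz_i\in\X^2$ have disjoint supports. Differentiating the constraints twice gives $D\zz_i=0$ and $Q(\zz_i,\zz_i)=0$. So $\zz=\sum\zz_i$ is a zero of $Q$.

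Suppose that it is not regular. Then $Q(\zz,\cdot)(X)=0$ on $\ker D$ for some $X\neq0$ in $\mathfrak k$. Since $D$ has closed range, there is a distribution $X'$ with
\begin{equation}\label{adj}
D^2\Phi(\hat d)(\zz,\cdot)^*X=D^*X'.
\end{equation}
Choose $i$ with $\xi_i(X(x_i))\neq0$. By \cite[Lemma 3.1]{KLU}, the $i$-th linearized solution $(\dot g,\dot\phi)$ is conormal near $x_i$ to a null hypersurface with conormal $\xi_i$. By \eqref{P} the principal symbol of $\dot\phi$ is transported on its own, so it is non-zero at $(x_i,\xi_i)$. Hence there is $r$ such that, on $\Sigma$ near $x_i$, the fields $(\dot g,\dot\phi)$ are in $H^r$ and their first derivatives are in $H^{r-1}$, while $X\dot\phi$ is not in $H^r$.

The $a$- and $\pi$-components of the left side of \eqref{adj} are then in $H^{r-2}$ and $H^{r-1}$. So $X'\in H^r$ near $x_i$, by \eqref{reg}. The $p$-component of $D^*X$ is a non-vanishing multiple of $Np+Y\phi$, and it contains no derivatives of $X$. Hence the $p$-component of the right side of \eqref{adj} is in $H^r$. On the left side it is a non-vanishing multiple of $X\dot\phi$, modulo $H^r$. This is a contradiction.
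\end{proof}

\end{document}
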